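# On the scalar curvature integral of collapsed Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider integrals of the scalar curvature over geodesic balls in complete Kähler manifolds with Ricci curvature bounded below, assuming no lower bound on volume. When the Ricci curvature is nonnegative and the Kähler form is exact, as it is for every Kähler metric on $\mathbf C^n$, we prove Yau's conjectured bound $\int_{B(p,r)}R\le C(n)r^{2n-2}$. We also prove Naber's local form of the conjecture for polarized Kähler manifolds. Both statements are false for Riemannian manifolds.

## 1. Introduction

The Cohn-Vossen inequality bounds the total curvature of a complete surface. Yau ([23], Problem 9) asked whether, on a complete $m$-manifold with $Rc\ge0$, the quantity $r^{2-m}\int_{B(p,r)}R$ remains bounded as $r\to\infty$. Naber ([18], Conjecture 3.5) proposed a local form: a lower Ricci bound should give a dimensional bound for $\int_{B(p,1)}R$. Petrunin [19] proved this under a lower bound on sectional curvature. For Ricci curvature both statements are false, by the recent examples of Hao–Zhu [13], Xu [21] and Cheng [6].

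The Kähler case, where the problem was studied on $\mathbf C^n$ by Yang [22], has remained open. Liu–Székelyhidi [17] proved the local bound for polarized Kähler manifolds, and Jiang–Liu [14] recently removed the polarization. Both results require a lower bound on volume, so they reach Yau's question only under Euclidean volume growth. In this paper we remove the volume assumption for polarized and for exact Kähler forms.

The main difficulty is one of scale. A holomorphic $n$-form with values in a line bundle of curvature $t\omega$ leads to the bound $\int_{B(p,1)}R\le CtV$, where $V$ is the volume of $B(p,1)$. We therefore need such a form when $t$ is of order $V^{-1}$. But the ball may look Euclidean only at scales below $V$, and there the usual peak sections require $t$ of order $V^{-2}$.

To close this gap we use two ingredients that loosely resemble those of Cao's dimension reduction for the Kähler–Ricci flow [3], which builds on Hamilton [12]. The first is to change base point and scale so that flat directions split off. The second is to compare a top Chern integral with the contributions of individual regions. Here the first gives a ball with $2n-1$ flat directions. The second shows that its coordinate functions agree at most points with global quasi-plurisubharmonic functions. Convex functions of these supply the missing curvature.

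We write $dd^c=\sqrt{-1}\partial\bar\partial$, $\Delta=\operatorname{tr}_\omega dd^c$, and $R$ for the trace of the Ricci form. Volume is denoted by $|\cdot|$ and averages by $\operatorname{Av}$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on the dimension.

**Definition.** Let $q>0$. A Kähler manifold $(X^n,\omega)$ is *$q$-polarized* if it carries a Hermitian holomorphic line bundle with curvature form $q\omega$. That is, $-dd^c\log|e|^2=q\omega$ for local holomorphic frames $e$. It is *polarized* if this holds with $q=1$.

Our first result is the following estimate.

**Theorem 1.1.** *Let $(X^n,\omega)$ be a complete $q$-polarized Kähler manifold with $Rc\ge-r^{-2}$ for some $r>0$. Then for every $p\in X$,*
$$\int_{B(p,r)}|Rc|\le C(n)\left(r^{2n-2}+q\,|B(p,r)|\right).$$

**Corollary 1.1.** *Let $(X^n,\omega)$ be a complete Kähler manifold with $Rc\ge0$ and $[\omega]=0$ in $H^2(X,\mathbf R)$. Then*
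$$\int_{B(p,r)}R\le C(n)\,r^{2n-2}\qquad\text{for all } p\in X,\ r>0 .$$
*In particular this holds whenever $b_2(X)=0$, and so for $X=\mathbf C^n$.*

**Corollary 1.2.** *On a complete polarized Kähler manifold with $Rc\ge-1$, every unit ball satisfies $\int_{B(p,1)}|Rc|\le C(n)$.*

Theorem 1.1 follows from our second result, an effective nonvanishing theorem.

**Theorem 1.2.** *There is $A=A(n)$ with the following property. Let $(X^n,\omega)$ be a complete Kähler manifold with $Rc\ge-1$. Let $L$ be a Hermitian holomorphic line bundle with curvature $t\omega$, where $t\ge A/|B(p,1)|$. Then there is a nonzero $L$-valued holomorphic $n$-form $\Omega$ with*
$$\int_X|\Omega|^2\le e^{Ct}\int_{B(p,1)}|\Omega|^2 .$$

**Remark.** The orders are optimal. The product of the cigar soliton with $\mathbf C^{n-1}$ is collapsed at infinity, and its curvature integral grows like $r^{2n-2}$. On $\mathbf{CP}^1\times\mathbf C^{n-1}$, with a sphere of small area $\varepsilon$, unit balls have volume of order $\varepsilon$, and $K_X\otimes L$ has no sections unless $t\varepsilon\ge4\pi$.

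**Remark.** We do not settle Yau's question for arbitrary Kähler classes. Theorem 1.1 says nothing if no multiple of $[\omega]$ is integral. For a nonzero integral class it gives Yau's bound only when $|B(p,r)|=O(r^{2n-2})$.

**Remark.** Several ideas are borrowed. The covering argument of Section 2 is related to the rescaling theorem of Kapovitch–Wilking [15], and Corollary 2.2 is close in spirit to the volume estimates of Kong–Zhu [16]. The use of contact sets of envelopes comes from Berman [2], and the concentration of curvature to produce sections from Demailly [9]. The $\bar\partial$-correction is as in Donaldson–Sun [10]. Sections of the canonical bundle are also used to bound $\int R$ in [17] and [14].

## 2. A dimension reduction theorem for collapsed balls

In this section $M$ is a complete Riemannian manifold of real dimension $m\ge 2$ with $Rc\ge-1$. We show that one can split off one more direction at a controlled cost in volume.

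Fix a metric inducing the pointed Gromov–Hausdorff topology. We call $B(x,r)$ *$(k,\delta)$-split* if $r\le\delta$ and $(M,r^{-1}d,x)$ is within $\delta$ of a product $\mathbf R^k\times Z$, with $Z$ a proper geodesic space. For a harmonic map $b=(b_1,\dots,b_k)$ put
$$e_r(b)=\sum_{i,j}|\langle\nabla b_i,\nabla b_j\rangle-\delta_{ij}|+r^2\sum_i|\nabla^2b_i|^2 .$$
We use four standard facts from [4], [5], [7]. For (b) see also the Product Lemma of [15].

**(a)** Given $\varepsilon>0$ there is $\delta>0$ such that every $(k,\delta)$-split ball $B(x,r)$ has a harmonic map $b:B(x,10r)\to\mathbf R^k$ with $b(x)=0$, $|\nabla b|\le C$ and $\operatorname{Av}_{B(x,10r)}e_r(b)\le\varepsilon$.

**(b)** Let $r_j\le1$ and $\varrho_j/r_j\to0$. Let $b^j$ be harmonic on $B(y_j,r_j)\subset M_j$, with $|\nabla b^j|\le C$ and $\sup_{\varrho\le r_j}\operatorname{Av}_{B(y_j,\varrho)}e_{r_j}(b^j)\to0$. Then a subsequence of $(M_j,\varrho_j^{-1}d,y_j)$ converges to a product $\mathbf R^k\times Z$, and $\varrho_j^{-1}(b^j-b^j(y_j))$ converges to the projection.

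**(c)** A limit of $m$-manifolds with $Rc\ge-o(1)$ splits along any line it contains.

**(d)** Given $\varepsilon>0$ there is $\delta>0$ such that, if $B(x,r)$ is $(m,\delta)$-split, then $(M,\varrho^{-1}d,x)$ is within $\varepsilon$ of $\mathbf R^m$ for every $\varrho\le r$.

**Theorem 2.1.** *Let $0\le k<m$ and $0<\delta<1$. There are $\delta',c>0$, depending only on $m$ and $\delta$, with the following property. Suppose $B(x,r)$ is $(k,\delta')$-split, and $N$ is a measurable set with $|N\cap B(x,2r)|\le\delta'|B(x,r)|$. Then there is a $(k+1,\delta)$-split ball $B(x',r')$ with $x'\in B(x,2r)\setminus N$, $r'\le r$, and*
$$\frac{|B(x',r')|}{r'^{\,k}}\ge c\,\frac{|B(x,r)|}{r^k}. \tag{1}$$

**Proof.** Let $\varepsilon>0$ be small, to be fixed in terms of $\delta$, and take $b$ from (a). Let $G$ be the set of $y\in B(x,r)$ such that
$$\operatorname{Av}_{B(y,\varrho)}\big(e_r(b)+1_N\big)\le\varepsilon\qquad\text{for all }\varrho\le r .$$
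By the weak type maximal inequality, $|G|\ge\frac12|B(x,r)|$ once $\delta'$ is small in terms of $\varepsilon$.

Call a scale $\varrho$ *thick* at $y$ if some $y'$ satisfies $d(y,y')=\varrho$ and $|b(y)-b(y')|\le\varrho/2$. Since $k<m$, the differential $db(y)$ has a kernel, so all small scales are thick. Let $\varrho(y)>0$ be the largest thick scale not exceeding $\varepsilon r$. By the Vitali lemma there are disjoint balls $B(y_\alpha,\varrho_\alpha)$, with $y_\alpha\in G$ and $\varrho_\alpha=\varrho(y_\alpha)$, whose fivefold enlargements cover $G$.

Divide the centers into at most $C(\varepsilon)$ groups of diameter at most $\varepsilon r$. If $y_\alpha\ne y_\beta$ lie in one group, their distance is at least $\varrho_\alpha+\varrho_\beta$, so it is not a thick scale at $y_\alpha$. Hence
$$|b(y_\alpha)-b(y_\beta)|>\tfrac12(\varrho_\alpha+\varrho_\beta).$$
Within a group, the balls $B(b(y_\alpha),\varrho_\alpha/2)\subset\mathbf R^k$ are thus disjoint, and they lie in a ball of radius $Cr$. (For $k=0$ each group has at most one member.) It follows that $\sum\varrho_\alpha^k\le C(\varepsilon)r^k$.

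On the other hand, volume doubling gives $\sum|B(y_\alpha,\varrho_\alpha)|\ge c|B(x,r)|$. So one of these balls, say $B(y,\varrho)$, satisfies
$$\varrho^{-k}|B(y,\varrho)|\ge c(\varepsilon)\,r^{-k}|B(x,r)| . \tag{2}$$

We claim that for small $\varepsilon$ there is a $(k+1,\delta)$-split ball $B(x',r')$ with $x'\in B(y,\varrho)\setminus N$ and $\varepsilon\varrho\le r'\le\varrho$. Then (1) follows from (2) and volume comparison.

Suppose the claim fails along a sequence $\varepsilon_j\to0$. By (b), the manifolds rescaled by $\varrho_j^{-1}$ subconverge to $\mathbf R^k\times Z$. Thickness shows that $Z$ has a point at distance at least $\sqrt3/2$ from the base point. Let $\hat y$ be the point at distance $1/2$ along a segment in $\{0\}\times Z$ leading to it.

By (c), every tangent cone at $\hat y$ splits off $\mathbf R^{k+1}$. So for some fixed $\theta\in(0,1)$, the limit rescaled by $\theta^{-1}$ at $\hat y$ is within $\delta/2$ of such a product. The density of $N_j$ in $B(y_j,\varrho_j)$ tends to zero, so by volume comparison there are points $x_j'\notin N_j$ converging to $\hat y$. For large $j$ the ball $B(x_j',\theta\varrho_j)$ is $(k+1,\delta)$-split, a contradiction. $\Box$

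**Corollary 2.2.** *For every $p\in M$ and $0<\delta<1$ there is an $(m-1,\delta)$-split ball $B(x,\ell)$ with $B(x,10\ell)\subset B(p,1)$ and*
$$|B(x,\ell)|\ge c(m,\delta)\,\ell^{m-2}|B(p,1)| .$$

**Proof.** Put $\delta_{m-1}=\delta$ and, going down, $\delta_k=\min\{\delta'(\delta_{k+1}),1/(100m)\}$. Start from the $(0,\delta_0)$-split ball $B_0=B(p,\delta_0)$, and apply Theorem 2.1 with $N=\emptyset$ for $k=0,\dots,m-2$. The resulting balls $B_k$ have radii $r_k\le 1/(100m)$, and
$$r_{k+1}^{-k}|B_{k+1}|\ge c\,r_k^{-k}|B_k|\ge c\,r_k^{1-k}|B_k| .$$
Since $|B_1|\ge c|B(p,1)|$, the ball $B_{m-1}$ has the required properties. $\Box$

## 3. Envelopes, charts and $L^2$ estimates

We collect here the known analytic results that we need. Throughout, $(X^n,\omega)$ is a complete Kähler manifold with $Rc\ge-1$.

**Proposition 3.1** (Cheeger–Colding [4], Saloff-Coste [20]). *Let $r\le10$ and $\Gamma\ge0$.*

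1. *There is a smooth cutoff $0\le\xi\le1$, equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$, with $r|\nabla\xi|+r^2|\Delta\xi|\le C$.*
2. *If $y\ge0$ and $\Delta y\le\Gamma$ on $B(x,2r)$, then $\operatorname{Av}_{B(x,r)}y\le C(\inf_{B(x,r)}y+\Gamma r^2)$.*
3. *If $\Delta f\ge-\Gamma$ on $B(x,2r)$, then $\sup_{B(x,r)}f\le C(\operatorname{Av}_{B(x,2r)}f_++\Gamma r^2)$.*

In (2) and (3) the differential inequalities are distributional, and we use the semicontinuous representatives. We shall also use the Poincaré inequality and the Cheng–Yau gradient estimate.

For a bounded smooth function $\psi$, let $P\psi$ be the supremum of all $\omega$-plurisubharmonic functions below $\psi$. It is $\omega$-plurisubharmonic, and $\inf\psi\le P\psi\le\psi$.

**Proposition 3.2** (Bedford–Taylor [1]; see also [2], [11]). *If $\Delta\psi\le a$ with $a\ge0$, and $u=P\psi$, then*
$$(\omega+dd^cu)^n\le(1+a)^n\,1_{\{u=\psi\}}\,\omega^n .$$

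We recall the argument, which is local. The left side vanishes on $\{u<\psi\}$ by balayage. At a contact point $\omega+dd^c\psi\ge0$, so near it both $u$ and $\psi$ are $(1+\varepsilon)\omega$-plurisubharmonic. If $v\le v'$ are bounded plurisubharmonic functions, then $(dd^cv)^n\le(dd^cv')^n$ on $\{v=v'\}$. Now use the arithmetic-geometric mean inequality and let $\varepsilon\to0$.

**Proposition 3.3** (Liu–Székelyhidi [17]). *Given $\eta\in(0,1)$ there is $\varepsilon>0$ with the following property. Suppose $r\le\varepsilon$ and $(X,r^{-1}d,x)$ is within $\varepsilon$ of $\mathbf C^n$. Then there is a holomorphic chart $z:B(x,4r)\to\mathbf C^n$ with $z(x)=0$ and*
$$\big|\,|z(x')-z(x'')|-r^{-1}d(x',x'')\big|\le\eta .$$
*Moreover $\omega=dd^c\phi$ on $B(x,4r)$, with $|\phi|\le Cr^2$.*

**Proposition 3.4** (Demailly [8], Théorème 5.1). *Let $L$ have curvature $t\omega$, and let $\varphi$ be a quasi-plurisubharmonic function with $t\omega+dd^c\varphi\ge0$. Let $\Theta$ be the absolutely continuous part of this current. If $\gamma$ is a $\bar\partial$-closed $L$-valued $(n,1)$-form with $\int|\gamma|^2_\Theta e^{-\varphi}<\infty$, then there is $\sigma'$ with $\bar\partial\sigma'=\gamma$ and*
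$$\int_X|\sigma'|^2e^{-\varphi}\le\int_X|\gamma|_\Theta^2e^{-\varphi}.$$

## 4. The proof of the main results

**Proof of Theorem 1.2.** Put $m=2n$ and $V=|B(p,1)|$. We first show that an envelope touches its obstacle at most points. The reason is that the top Chern integral of $L$ is almost unchanged by a small change of metric, while only the contact set can carry it.

**Proposition 4.1.** *Let $\ell\le1$ and $a\le1$. Let $\psi$ be smooth on $X$, with $|\psi|\le a\ell^2$ and $\Delta\psi\le a$. Then*
$$|\{P\psi<\psi\}\cap B(x,2\ell)|\le C\sqrt a\,|B(x,\ell)| .$$

**Proof.** Rescale so that $\ell=1$. Put $u=P\psi$ and $\omega_u=\omega+dd^cu$, so that $|u|\le a$. Let $\xi$ be a cutoff equal to $1$ on $B(x,2)$ and supported in $B(x,4)$. Define
$$M_j(s)=\int_{B(x,4)}\xi^s\,\omega_u^j\wedge\omega^{n-j},\qquad T_j=\omega_u^j\wedge\omega^{n-1-j}.$$
For $j<n$ and even $s$ with $2\le s\le2n$, put $D=\int\xi^s\sqrt{-1}\,\partial u\wedge\bar\partial u\wedge T_j$. Integrate by parts, using $0\le u+a\le2a$, $-dd^cu\le\omega$ and the Cauchy–Schwarz inequality. This gives
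$$D\le2aM_j(s)+CaD^{1/2}M_j(s-2)^{1/2},$$
and so $D\le CaM_j(s-2)$. A second integration by parts gives
$$|M_{j+1}(s)-M_j(s)|\le CD^{1/2}M_j(s-2)^{1/2}\le C\sqrt a\,M_j(s-2).$$
By induction $M_j(2j)\le C|B(x,1)|$. Taking $s=2n$ and summing over $j$, we get
$$\int\xi^{2n}\omega_u^n\ge\int\xi^{2n}\omega^n-C\sqrt a\,|B(x,1)| .$$
By Proposition 3.2 the left side is at most $(1+a)^n\int_{\{u=\psi\}}\xi^{2n}\omega^n$. The assertion follows. $\Box$

Next we choose the point at which the section will be concentrated.

**Lemma 4.2.** *For $0<\delta<1/8$ there are $a,c_1\in(0,1)$, depending only on $n$ and $\delta$, such that the following objects exist:*

- *a ball with $B(x,10\ell)\subset B(p,1)$, and a harmonic map $b:B(x,10\ell)\to\mathbf R^{m-1}$ with $|\nabla b|\le C$;*
- *$\omega$-plurisubharmonic functions $u_1,\dots,u_{m-1}$ on $X$ with $|u_i|\le C$;*
- *a point $x_0\in B(x,2\ell)$ and a radius $r_1\le\ell$.*

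*They satisfy:*

1. *$u_i\le a\ell b_i$ on $B(x,3\ell)$, with equality at $x_0$;*
2. *$\operatorname{Av}_{B(x_0,\varrho)}e_\ell(b)\le\delta$ for all $\varrho\le\ell$;*
3. *$B(x_0,r_1)$ is $(m,\delta)$-split, and $\ell r_1\ge c_1V$.*

**Proof.** Let $\delta'$ be given by Theorem 2.1 for $k=m-1$. Take $B(x,\ell)$ from Corollary 2.2, with splitting parameter $\delta''\le\delta'$, and take $b$ from (a). Let $\xi$ be a cutoff equal to $1$ on $B(x,3\ell)$ and supported in $B(x,6\ell)$. Put
$$\psi_i=a\ell\,\xi b_i,\qquad u_i=P\psi_i .$$
Then $|\psi_i|\le Ca\ell^2$ and $|\Delta\psi_i|\le Ca$.

Let $N$ be the set of points of $B(x,2\ell)$ at which some $u_i<\psi_i$, or at which the condition in (2) fails. By Proposition 4.1 and the maximal inequality, $|N|\le\delta'|B(x,\ell)|$ if $a$ and $\delta''$ are small in terms of $\delta$.

Theorem 2.1 now gives an $(m,\delta)$-split ball $B(x_0,r_1)$ with $x_0\notin N$. With $c$ depending on $\delta$, we have
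$$Cr_1\ge\frac{|B(x_0,r_1)|}{r_1^{m-1}}\ge c\,\frac{|B(x,\ell)|}{\ell^{m-1}}\ge c\,\frac V\ell .$$
This proves (3). $\Box$

Let $K\ge4$ be large and $\lambda\in(0,1)$ small. They will be fixed at the end in terms of $n$, and $\delta$ will be small in terms of $K$. Until then, $C$ and $c$ are independent of all three. Take $A\ge(c_1\delta a^2\lambda^2)^{-1}$, large enough that also $t\ge1$. Define
$$r=\frac1{a\lambda t\ell},\qquad \tau=tr^2=\frac r{a\lambda\ell}.$$
Since $t\ge A/V$, Lemma 4.2(3) gives $r\le\delta a\lambda r_1$. In particular $r\le\delta r_1\le\delta\ell$ and $\tau\le1$.

Put
$$\beta_i=\frac{b_i-b_i(x_0)}r,\qquad w_i=\lambda t\,\big(u_i-u_i(x_0)\big).$$
The functions $w_i$ are defined on all of $X$, and
$$dd^cw_i\ge-\lambda t\,\omega,\qquad |w_i|\le Ct. \tag{3}$$
On $B(x_0,8r)\subset B(x,3\ell)$, the differences $y_i=\beta_i-w_i$ satisfy
$$y_i\ge0,\qquad y_i(x_0)=0,\qquad\Delta y_i\le n\lambda t. \tag{4}$$

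We shall use one fact from linear algebra. Every complex line in $\mathbf C^n$ meets every real hyperplane in a nonzero vector. Hence, if $m-1$ real covectors $\alpha_i$ have Gram matrix at least $\kappa I$, then
$$\sum_i\big(\alpha_i(v)^2+\alpha_i(Jv)^2\big)\ge\kappa|v|^2\qquad\text{for all }v. \tag{5}$$

**Lemma 4.3.** *There is a set $G\subset B(x_0,2r)$ with $|B(x_0,2r)\setminus G|\le CK\lambda\tau\,r^m$ such that, almost everywhere on $G$,*
$$y_i\le\frac1K\ \text{ for all } i,\qquad\sum_i\sqrt{-1}\,\partial w_i\wedge\bar\partial w_i\ge c\,r^{-2}\omega .$$

**Proof.** By (4) and Proposition 3.1(2), $\operatorname{Av}_{B(x_0,4r)}y_i\le C\lambda\tau$. Also
$$\Delta(1-e^{-y_i})\le n\lambda t-c\,e^{-y_i}|\nabla y_i|^2 .$$
Integrate this against a cutoff from Proposition 3.1(1), and use $0\le1-e^{-y_i}\le y_i$. We obtain
$$r^2\operatorname{Av}_{B(x_0,2r)}e^{-y_i}|\nabla y_i|^2\le C\lambda\tau .$$

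Let $H=(\langle\nabla b_i,\nabla b_j\rangle)$, and let $\bar H$ be its average over $B(x_0,2r)$. Lemma 4.2(2) and the Poincaré inequality give $|\bar H-I|\le\delta$ and
$$\operatorname{Av}_{B(x_0,2r)}|H-\bar H|^2\le Cr^2/\ell^2\le C\lambda\tau .$$

Let $G$ be the set where $y_i\le1/K$ and $r|\nabla y_i|\le c_0$ for all $i$, and $|H-\bar H|\le c_0$. Here $c_0=c_0(n)$ is small. Chebyshev's inequality bounds the measure of the complement as stated. On $G$, the vectors $r\nabla w_i=\nabla b_i-r\nabla y_i$ have Gram matrix at least $\frac12I$ when $\delta$ is small. Now apply (5). $\Box$

We next choose coordinates. If $\delta$ is small, then (d) and Proposition 3.3 give a chart $z$ on $B(x_0,4r)$ with $\eta=1/K$. We can also arrange that
$$|\beta_i-\operatorname{Re}\zeta_i(z)|\le1/K, \tag{6}$$
where the $\zeta_i$ are complex linear forms whose real parts are orthonormal. Indeed, along any sequence with $\delta\to0$, the rescaled manifolds converge to $\mathbf R^m$, and the charts can be chosen to subconverge to a linear isometry. By (b) and Lemma 4.2(2), the maps $\beta$ subconverge to an orthogonal projection.

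By (5) we have
$$|z|^2\le\sum_i|\zeta_i|^2\le2|z|^2 .$$
The image of the chart contains the ball $\{|z|<3\}$, since the image of $\partial B(x_0,7r/2)$ lies outside it. Over this ball $L$ has a holomorphic frame $e$ with $|e|^2=e^{-t\phi}$. Since $\tau\le1$, we have $c\le|e|^2\le C$. The set $\{|z|\le1\}$ lies in $B(x_0,2r)$, and there $|\nabla z|\le C/r$ by the gradient estimate.

We now define the weight. Fix a smooth, convex, nondecreasing function $F\ge0$ with bounded derivative, such that $F(s)=(s+3)^2$ on $[-2,2]$. Put
$$\varphi=K\sum_iF(w_i).$$
By (3),
$$t\omega+dd^c\varphi\ge(1-CK\lambda)\,t\omega+K\sum_iF''(w_i)\sqrt{-1}\,\partial w_i\wedge\bar\partial w_i .$$
Take $\lambda$ so small that $CK\lambda\le\frac12$. On $G\cap\{|z|\le1\}$ we have $|w_i|\le2$, and hence $F''(w_i)=2$. So the form $\Theta$ of Proposition 3.4 satisfies, almost everywhere,
$$\Theta\ge\tfrac12t\,\omega\ \text{ on }X,\qquad\Theta\ge cKr^{-2}\omega\ \text{ on }G\cap\{|z|\le1\}. \tag{7}$$

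Consider the holomorphic function
$$h=\exp\Big(\frac K2\sum_i\big(9+6\zeta_i+\tfrac12\zeta_i^2\big)\Big).$$
For $|z|\le1$ it satisfies
$$|h|^2=\exp\Big(K\sum_iF(\operatorname{Re}\zeta_i)-\frac K2\sum_i|\zeta_i|^2\Big).$$
By (4) and (6), $w_i\le\operatorname{Re}\zeta_i+1/K$ throughout the chart. On $G$ we also have $w_i\ge\operatorname{Re}\zeta_i-2/K$. Since $F$ is nondecreasing, Lipschitz and nonnegative, it follows that on $\{|z|\le1\}$
$$c\,e^{-K|z|^2}\le|h|^2e^{-\varphi}\le e^{CK},\qquad\text{and}\qquad|h|^2e^{-\varphi}\le Ce^{-K|z|^2/2}\ \text{ on }G. \tag{8}$$

Let $\chi$ be a fixed smooth function of $|z|$, equal to $1$ for $|z|\le\frac12$ and to $0$ for $|z|\ge1$. Put
$$\sigma=\chi\,h\;dz_1\wedge\dots\wedge dz_n\otimes e .$$
The measure $|dz_1\wedge\dots\wedge dz_n|^2\omega^n$ is a constant multiple of Lebesgue measure in the chart. So (8) gives
$$\int|\sigma|^2e^{-\varphi}\ge cK^{-n}. \tag{9}$$

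To estimate $\bar\partial\sigma$, note that it is supported in $\{\frac12\le|z|\le1\}$. There $|\nabla\chi|^2\le Cr^{-2}$ and $|dz_1\wedge\dots\wedge dz_n|^2\le Cr^{-m}$. By (7), $|\bar\partial\chi|^2_\Theta$ is at most $C/K$ on $G$ and at most $C/\tau$ off $G$. Using (8) and Lemma 4.3, we find
$$\int|\bar\partial\sigma|^2_\Theta e^{-\varphi}\le Ce^{-K/8}+\frac C\tau\,e^{CK}\cdot K\lambda\tau=Ce^{-K/8}+CKe^{CK}\lambda. \tag{10}$$

Now fix $K$ large, and then $\lambda$ small, so that the right side of (10) is at most a quarter of the right side of (9). This fixes $\delta$ and $A$ in terms of $n$. From here on $C$ may depend on these choices.

Proposition 3.4 gives $\sigma'$ with $\bar\partial\sigma'=\bar\partial\sigma$ and $\|\sigma'\|\le\frac12\|\sigma\|$ in $L^2(e^{-\varphi})$. The form $\Omega=\sigma-\sigma'$ is holomorphic, and $\|\Omega\|\le\frac32\|\sigma\|$. Since $\sigma$ is supported in $B(p,1)$, the norm of $\Omega$ over that ball is at least $\frac12\|\sigma\|$. Thus
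$$0<\int_X|\Omega|^2e^{-\varphi}\le9\int_{B(p,1)}|\Omega|^2e^{-\varphi}.$$
Finally $0\le\varphi\le Ct$ by (3), and Theorem 1.2 follows. $\Box$

**Proof of Theorem 1.1.** The statement is invariant under scaling, so we may take $r=1$. Put $V=|B(p,1)|$, and let $t$ be the least positive integer multiple of $q$ with $t\ge A/V$. Then
$$1\le t\le A/V+q .$$
A power of the polarizing bundle has curvature $t\omega$. Take $\Omega$ from Theorem 1.2, normalized by $\int_X|\Omega|^2=V$, and put $f=\log|\Omega|^2$. The Poincaré–Lelong formula gives
$$\Delta f\ge R-nt\ge-Ct. \tag{11}$$

Since $f_+\le|\Omega|^2$, Proposition 3.1(3) shows that $f\le C_1t$ on $B(p,4)$, with $C_1=C_1(n)$. By Theorem 1.2, $f\ge-Ct$ at some point of $B(p,1)$. Applying Proposition 3.1(2) to $C_1t-f$, we get
$$\operatorname{Av}_{B(p,2)}|f|\le Ct .$$

Let $\xi$ be a cutoff equal to $1$ on $B(p,1)$ and supported in $B(p,2)$. Then (11) gives
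$$\int\xi R\le nt\int\xi+\int f\,\Delta\xi\le CtV\le C(1+qV).$$
Since $Rc\ge-1$, we have $|Rc|\le C(R+C)$ and $V\le C$. The theorem follows. $\Box$

**Proof of Corollary 1.1.** Write $\omega=d\theta$ with $\theta$ real. For any $q>0$, the unitary connection $d-\sqrt{-1}\,q\theta$ on the trivial line bundle has curvature form $q\omega$. This form is of type $(1,1)$, so the connection defines a holomorphic structure, and $X$ is $q$-polarized. Apply Theorem 1.1 and let $q\to0$. $\Box$

**Proof of Corollary 1.2.** Take $q=r=1$ in Theorem 1.1, and use $|B(p,1)|\le C(n)$. $\Box$
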